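\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Dim}{\operatorname{Dim}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\begin{document}
\title[Conformally flat manifolds with free holonomy]{On the topology of closed conformally flat manifolds with free holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed conformally flat manifold of dimension $n\geq 10^4$ whose holonomy group is discrete and free is uniformized by a Schottky group. In particular, it is diffeomorphic to a connected sum of sphere bundles over the circle. This is known to fail in dimension $3$. The main step is the bound $\delta(\Gamma)\leq (1-c)n$, with an absolute constant $c>0$, for the critical exponent of every discrete free group of M\"obius transformations of $S^n$, $n\geq 3$.

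\medskip
\noindent AMS Math. Subj. Classification: 53C18, 30F40, 57M50, 20F67.
\end{abstract}

\maketitle

\section{Introduction}
Closed (locally) conformally flat manifolds are well understood when their fundamental group is small. Kuiper (\cite{Ku}) showed that the simply connected ones are round spheres. Goldman (\cite{Go}) and Kamishima (\cite{Kam}) classified those with virtually nilpotent and virtually solvable groups. For arbitrary groups no classification is to be expected: by a theorem of M.~Kapovich (\cite{Ka1}) every closed spin $4$-manifold is a connected summand of a conformally flat one.

Free groups are the first case beyond the solvable ones. Here the model examples are the connected sums of $S^{n-1}$-bundles over the circle, and several theorems single them out by geometric assumptions. Do Carmo, Dajczer and Mercuri (\cite{DDM}) and Pinkall (\cite{Pi}) obtained them as the closed conformally flat hypersurfaces of dimension $n\geq 4$. Funar (\cite{Fu}) obtained them from metrics of quasi-constant sectional curvature satisfying a positivity condition, and suggested that such metrics always give rise to an action of the fundamental group on a real tree.

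One may ask whether a free action on a tree suffices to determine the manifold, with no assumption on the curvature. For discrete groups acting on $S^2$ the answer is positive, by Maskit's characterization of Schottky groups (\cite{Mas}). For $S^3$ it is negative. Bestvina and Cooper (\cite{BC}) constructed a discrete free group whose limit set is a wild Cantor set, and Matsumoto (\cite{Mat}) gave examples without parabolic elements, see (\cite{Ka3}, section 7). In higher dimensions the positive results known to us require a small limit set, as in the case of positive scalar curvature (\cite{SY}) or in the work of Hou (\cite{Hou}).

We will show that the answer becomes positive again when the dimension is large.

A conformally flat $n$-manifold $M$, $n\geq 3$, has a developing map $\dev:\widetilde M\to S^n$, which is equivariant with respect to a homomorphism from $\pi_1(M)$ to the M\"obius group $G={\rm Isom}(\HH^{n+1})$. The image $\Gamma$ of this homomorphism is the \emph{holonomy group}. When $\Gamma$ is discrete we denote by $\Lambda$ its limit set and by $\Omega=S^n-\Lambda$ its domain of discontinuity.

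\begin{definition}
A subgroup of $G$ is a \emph{Schottky group} if it has generators $\gamma_1,\ldots,\gamma_r$ such that $\gamma_i$ maps the complement of $B_i$ onto the interior of $B_i'$, where $B_1,B_1',\ldots,B_r,B_r'$ are disjoint closed topological balls in $S^n$ with smooth boundaries. It is \emph{classical} if the balls can be chosen round.
\end{definition}

Our first result is:

\begin{theorem}\label{main}
Let $M$ be a closed connected conformally flat manifold of dimension $n\geq 10^4$ whose holonomy group $\Gamma$ is discrete.
\begin{enumerate}
\item If $\Gamma$ is free, then it is a Schottky group, $M$ is conformally equivalent to $\Omega/\Gamma$, and $M$ is diffeomorphic to a connected sum of $S^{n-1}$-bundles over the circle.
\item If $\Gamma$ is isomorphic to the fundamental group of a closed hyperbolic manifold $F$ of dimension $k\in\{2,3\}$, then $M$ is conformally equivalent to $\Omega/\Gamma$ and diffeomorphic to an $S^{n-k}$-bundle over $F$.
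\end{enumerate}
\end{theorem}

The bundles may be non-orientable, and the empty connected sum stands for $S^n$. Nothing is assumed about the curvature, the developing map or the kernel of the holonomy.

\begin{corollary}\label{handlebody}
For $n\geq 10^4$, every convex cocompact free subgroup $\Gamma$ of $G$ is a Schottky group, and $\HH^{n+1}/\Gamma$ is diffeomorphic to the interior of a handlebody with handles of index $0$ and $1$.
\end{corollary}

The reason behind these statements is that free groups cannot grow fast. Recall that the \emph{critical exponent} $\delta(\Gamma)\leq n$ of a discrete group is the abscissa of convergence of the series $\sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}$, where $o\in\HH^{n+1}$. For convex cocompact groups it equals the Hausdorff dimension of $\Lambda$. Our second result is:

\begin{theorem}\label{gap}
Let $n\geq 3$ and let $\Gamma\subset G$ be a discrete free group, of finite or infinite rank.
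\begin{enumerate}
\item We have $\delta(\Gamma)\leq n-\frac{n}{3500}+1$. If $n\geq 10^4$, then $\delta(\Gamma)<n-2$.
\item We have $\delta(\Gamma)\leq (1-c)n$, where $c>0$ is independent of $n$ and $\Gamma$.
\end{enumerate}
\end{theorem}

Phillips and Sarnak (\cite{PS}) and Doyle (\cite{Do}) proved that the critical exponents of classical Schottky groups stay away from $n$. For general free groups this is false when $n=2$. Bowen (\cite{Bo}) proved it for odd $n\geq 3$, with a non-explicit gap depending on $n$, by using the middle $\ell^2$-Betti number of $\HH^{n+1}$. To our knowledge no gap was known for even $n\geq 4$. For the topological applications the gap has to exceed $2$, so its size is essential here.

The idea that $\ell^2$-homology in degree $2$ restricts the geometry of free groups comes from \cite{Bo}, and the dimension count we use goes back to Gaboriau (\cite{Ga}). The new point is to test $\Gamma$ against a $2$-dimensional building lying in $\HH^{n+1}$, whose chambers have a fixed size while its thickness grows exponentially with $n$. These buildings are due to Bourdon (\cite{Bou}). Their embedding is a variant of Kapovich's representations of polygons of finite groups (\cite{Ka2}), in which error-correcting codes keep the dimension small.

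\begin{remark}
We do not know what happens in Theorem \ref{main} when $4\leq n<10^4$, nor when $\pi_1(M)$ is free and the holonomy group is not discrete. The constants have not been optimized.
\end{remark}

\tableofcontents

Section 2 contains three general tools: a lower bound for spherical averages in terms of the critical exponent (Lemma \ref{spectral}), a vanishing result for $2$-cycles which stay near an orbit of a free group (Lemma \ref{cycles}), and a notion of dimension (Lemma \ref{rank}). In section 3 we embed the building (Proposition \ref{discrete}). Theorem \ref{gap} is proved in section 4, the key inequality being Proposition \ref{rectangle}. In section 5 we show that the developing map is injective as soon as $\delta(\Gamma)<n-2$ (Proposition \ref{injective}) and we deduce Theorem \ref{main}. Section 6 discusses sharpness.

\section{Preliminaries}
We use the hyperboloid model of $\HH^{n+1}$ in the Minkowski space $\R^{n+1,1}$, so that $\langle x,y\rangle=-\cosh d(x,y)$, with base point $o=(1,0,\ldots,0)$. In sections 2 and 4 the group $\Gamma\subset G$ is discrete and free, and $X=\Gamma\backslash\HH^{n+1}$.

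\subsection{Spherical averages}
The Haar measure on $\Gamma\backslash G$ is invariant under right translations. We normalize it so that, for every $x\in\HH^{n+1}$, the map $\Gamma g\mapsto\Gamma gx$ sends it to the Riemannian volume of $X$. Let $D\subset X$ be compact and let $\widetilde D$ be its preimage in $\HH^{n+1}$. We set
\[ m_D(x_1,\ldots,x_k)=\text{measure of }\{\Gamma g\,;\ gx_i\in\widetilde D\text{ for all }i\}.\]
This number depends only on the distances $d(x_i,x_j)$, because isometries between finite subsets extend to $\HH^{n+1}$. Moreover $m_D(x)=\vol(D)$.

Let $A_r$ be the operator which averages a $\Gamma$-invariant function over the spheres of radius $r$. It is a symmetric contraction of $L^2(X)$ preserving positivity, and $(A_r1_D,1_D)=m_D(x,y)$ when $d(x,y)=r$. For a convex combination $A$ of such operators, we denote by $\rho(A)$ the supremum of $(Af,f)$ over the continuous compactly supported functions $f\geq 0$ with $\|f\|_2=1$.

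\begin{lemma}\label{spectral}
Assume that $\delta(\Gamma)=n-\varepsilon>\frac n2$. If $A$ is a convex combination of finitely many $A_r$ with $r\leq r_0$, then $\rho(A)\geq(\cosh r_0)^{-\varepsilon}$.
\end{lemma}
\begin{proof}
By the theorem of Elstrodt, Patterson and Sullivan (\cite{Su}), the bottom of the spectrum of the Laplacian of $X$ is $\varepsilon(n-\varepsilon)$. The operator $A_r$ is a continuous function of the Laplacian, given by the spherical function. Its value at $\varepsilon(n-\varepsilon)$ is
\[\int_{S^n}(\cosh r-\omega_1\sinh r)^{-\varepsilon}\,d\omega\geq(\cosh r)^{-\varepsilon},\]
by Jensen's inequality, where $d\omega$ is the uniform probability measure. So the spectrum of $A$ contains a number at least $(\cosh r_0)^{-\varepsilon}$. Replacing $f$ by $|f|$ does not decrease $(Af,f)$, and the claim follows.
\end{proof}

Upper bounds for $\rho(A)$ can be checked on sets, by the following two standard inequalities.

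\begin{lemma}\label{sets}
Let $A$ be a convex combination of finitely many $A_r$.
\begin{enumerate}
\item If $\int_X(A1_D)^4\leq\eta\vol(D)$ for all compact $D$, then $\rho(A)\leq 2\eta^{1/4}$.
\item If $\beta>0$ and $(A1_D,1_D)\leq(1-\beta)\vol(D)$ for all compact $D$, then $\rho(A)\leq\sqrt{1-\beta^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be as in the definition of $\rho(A)$. Put $D_t=\{f\geq t\}$ and $v(t)=\vol(D_t)$, so that $2\int_0^\infty tv(t)\,dt=1$.

(1) By symmetry and H\"older's inequality,
\[(Af,f)=2\iint_{s<t}(A1_{D_s},1_{D_t})\,ds\,dt\leq 2\eta^{1/4}\iint_{s<t}v(s)^{1/4}v(t)^{3/4}\,ds\,dt.\]
The last integrand is at most $\frac14(s/t)^{3/2}v(s)+\frac34(t/s)^{1/2}v(t)$, whose integral over $\{0<s<t\}$ is $2\int tv(t)\,dt=1$.

(2) Let $\nu$ be the symmetric measure on $X\times X$ which represents $A$. Then $\nu(D\times(X-D))\geq\beta\vol(D)$. Applying this to the level sets of $f^2$, and then using the Cauchy--Schwarz inequality, we get
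\[\beta\leq\tfrac12\int|f(x)^2-f(y)^2|\,d\nu\leq\sqrt{1-(Af,f)}\,\sqrt{1+(Af,f)}.\qedhere\]
\end{proof}

\subsection{Cycles near an orbit of a free group}
Let $H\subset G$ be another discrete group. Suppose that $H$ acts properly and cocompactly on a contractible locally finite polyhedral complex $\Sigma$, and that the stabilizer $H_\tau$ of each cell $\tau$ fixes $\tau$ pointwise. Let $\iota$ be an $H$-equivariant map from the vertices of $\Sigma$ to $\HH^{n+1}$. Since $H$ is discrete, vertices whose images are at bounded distance in $\HH^{n+1}$ are at bounded distance in $\Sigma$. We write $\ell^2C_j$ for the space of square summable $j$-chains of $\Sigma$.

\begin{lemma}\label{cycles}
Let $g\in G$ and let $Y\subset\Sigma$ be a subcomplex such that $g\iota$ maps its vertices into a bounded neighborhood of $\Gamma o$. Then every cycle in $\ell^2C_2$ supported on $Y$ lies in $\partial(\ell^2C_3)$. In particular, it is zero if $\dim\Sigma=2$.
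\end{lemma}
\begin{proof}
Below, ``bounded'' means bounded independently of the cell under consideration. Let $T$ be the Cayley tree of $\Gamma$ with respect to a free basis. For each vertex $y$ of $Y$ choose $\phi(y)\in\Gamma$ such that $\phi(y)o$ is at bounded distance from $g\iota(y)$. For an edge $e$ of $Y$ from $y$ to $y'$, let $\phi(e)$ be the segment of $T$ from $\phi(y)$ to $\phi(y')$.

As $\Gamma$ is discrete, the elements $\phi(y)^{-1}\phi(y')$ range over a finite set. Hence $\phi(e)$ has bounded length, and $\gamma o$ is at bounded distance from $g\iota(y)$ for each vertex $\gamma$ of $\phi(e)$. If $\sigma$ is a $2$-cell of $Y$, then $\phi(\partial\sigma)$ is a $1$-cycle in a tree, so that
\[\phi(\partial\sigma)=0.\]

Let $T'\subset T$ be the union of all $\phi(y)$ and $\phi(e)$. For each vertex $\gamma$ of $T'$ there is a vertex $\psi(\gamma)$ of $\Sigma$ with $g\iota(\psi(\gamma))$ at bounded distance from $\gamma o$. The endpoints of an edge of $T'$ are then sent to vertices at bounded distance in $\Sigma$. Thus $\psi$ extends to a chain map sending edges to paths of bounded length. Likewise, there is a path $h_0(y)$ of bounded length from $\psi\phi(y)$ to $y$.

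For an edge $e$ of $Y$, the chain $e-\psi\phi(e)-h_0(\partial e)$ is an integral cycle of bounded $\ell^1$-norm, supported at bounded distance from $e$. There are finitely many such cycles up to the action of $H$, and $\Sigma$ is contractible. So this cycle bounds a $2$-chain $h_1(e)$ of bounded $\ell^1$-norm, supported at bounded distance from $e$. For a $2$-cell $\sigma$ of $Y$ we have
\[\partial h_1(\partial\sigma)=\partial\sigma-\psi\phi(\partial\sigma)=\partial\sigma.\]
In the same way we therefore find a $3$-chain $h_2(\sigma)$, with similar bounds, such that
\[\sigma=h_1(\partial\sigma)+\partial h_2(\sigma).\]
The operators $h_1$ and $h_2$ are bounded for the $\ell^2$-norms, because the balls of a given radius in $\Sigma$ contain a bounded number of cells. Hence $z=\partial h_2(z)$ for every square summable cycle $z$ on $Y$.
\end{proof}

\subsection{Dimensions of families of subspaces}
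By a \emph{family} we mean a collection $V=(V_g)_{g\in G}$ of closed subspaces of $\ell^2C_j$ such that $V_{\gamma gh}=h^{-1}V_g$ for $\gamma\in\Gamma$ and $h\in H$, and such that the orthogonal projections $\Pi_g$ onto $V_g$ have measurable matrix coefficients. We set
\[\Dim V=\sum_\tau\frac1{|H_\tau|}\int_{\Gamma\backslash G}(\Pi_g\tau,\tau)\,dg,\]
where $\tau$ runs over representatives of the $H$-orbits of $j$-cells. This dimension is monotone, and additive on orthogonal sums.

\begin{lemma}\label{rank}
If $V$ is a family in $\ell^2C_2$, then
\[\Dim V=\Dim(V\cap\ker\partial)+\Dim\overline{\partial V}.\]
\end{lemma}
\begin{proof}
Let $U_g$ be the partial isometry in the polar decomposition of $S_g=\partial\circ\Pi_g$. It is the strong limit of $S_g(S_g^*S_g+\frac1k)^{-1/2}$, so its matrix coefficients are measurable, and $U_{\gamma gh}=h^{-1}U_gh$. Its initial space is the orthogonal complement of $V_g\cap\ker\partial$ in $V_g$, and its final space is $\overline{\partial V_g}$. The dimension of the initial spaces is
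\[\sum_{\sigma,\tau}\frac1{|H_\sigma||H_\tau|}\sum_{h\in H}\int_{\Gamma\backslash G}|(U_g\sigma,h\tau)|^2\,dg,\]
where $\sigma$ and $\tau$ run over representatives of $2$-cells and edges. We have $(U_g\sigma,h\tau)=(U_{gh}h^{-1}\sigma,\tau)$. After the change of variable $gh\mapsto g$, the same sum is therefore the dimension of the final spaces.
\end{proof}

\section{A thick building in the hyperbolic space}
In this section $n\geq 4$ and $N=\lfloor\frac{n+4}8\rfloor\geq\frac{n-3}8$.

\subsection{A finite group with a well separated orbit}
The following is Varshamov's bound for linear codes.

\begin{lemma}\label{code}
There are a unit vector $e\in\R^N$ and a finite group $Q\subset O(N)$ of order $q\geq\exp(N/72)$ such that $\langle ae,e\rangle\leq\frac16$ for all $a\in Q-\{1\}$.
\end{lemma}
\begin{proof}
Take $e=N^{-1/2}(1,\ldots,1)$, and let $Q$ be maximal among the subgroups of the diagonal group $\{\pm1\}^N$ which satisfy the inequality. By maximality, each coset of $Q$ contains an element $a$ with $\langle ae,e\rangle>\frac16$. By Hoeffding's inequality there are at most $2^N\exp(-N/72)$ such elements.
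\end{proof}

\subsection{The building}
Let $P\subset\HH^2\subset\R^{2,1}$ be the regular right-angled octagon centered at $o$. Denote by $s_i$, $i\in\Z/8\Z$, its sides and by $e_i$ their inward unit normals. Then
\[\langle e_i,e_j\rangle=(2+\sqrt2)\cos\frac{(i-j)\pi}4-(1+\sqrt2).\]
Thus $e_i\perp e_{i+1}$, while the lines containing two distinct non-consecutive sides are at distance at least $\ell$, where $\cosh\ell=1+\sqrt2$. In suitable coordinates, the four vertices $s_{2j-1}\cap s_{2j}$ are
\[v_{\pm\pm}=(1+\sqrt2,\pm\varsigma,\pm\varsigma),\qquad\varsigma^2=1+\sqrt2.\]
Each side of $P$ contains exactly one of them.

Let $H$ be the group generated by eight copies $Q_i$ of $Q$, subject only to the relations $[Q_i,Q_{i+1}]=1$. Let $\Sigma$ be the quotient of $H\times P$ by the identifications $(h,x)\sim(ha,x)$ for $x\in s_i$ and $a\in Q_i$. This is Bourdon's building. The links of its vertices are complete bipartite graphs, and it is a CAT$(-1)$ space, hence contractible (see \cite{Bou} and \cite{BH}, II.12). The group $H$ acts simply transitively on the $2$-cells $hP$. There are eight orbits of edges, the stabilizer of $s_i$ being $Q_i$, and the stabilizer of the vertex $s_i\cap s_{i+1}$ is $Q_i\times Q_{i+1}$.

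Choose an orthogonal decomposition
\[\R^{n+1,1}=\R^{2,1}\oplus U_1\oplus\cdots\oplus U_8\oplus W,\qquad\dim U_i=N-1,\]
so that $\dim W=n+7-8N\geq 3$. Identify $E_i=\R e_i\oplus U_i$ isometrically with $\R^N$, in such a way that $e_i$ corresponds to $e$. Let $Q_i$ act on $E_i$ as in Lemma \ref{code} and trivially on $E_i^\perp$. Since $E_i\perp E_{i+1}$, this defines a homomorphism $H\to G$. The group $Q_i$ fixes $s_i$ pointwise, so the inclusion of $P$ extends to an equivariant map $\iota:\Sigma\to\HH^{n+1}$.

\begin{proposition}\label{discrete}
The homomorphism $H\to G$ is injective and has discrete image.
\end{proposition}
\begin{proof}
Let $\theta=\arccos\frac16$ and $k=\cot\frac\theta2$, so that $k^2=\frac75$. Denote by $u_i(x)$ the component of $x$ in $U_i$ and set
\[C_i=\{x\in\HH^{n+1}\,;\ \langle x,e_i\rangle>k|u_i(x)|\}.\]
This is the set of points whose projection to $E_i$ makes an angle smaller than $\theta/2$ with $e_i$. Therefore:
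\begin{itemize}
\item[(a)] $aC_i\cap C_i=\emptyset$ for $a\in Q_i-\{1\}$;
\item[(b)] $Q_{i\pm1}$ preserves $C_i$.
\end{itemize}
We claim that, moreover,
\begin{itemize}
\item[(c)] $C_i\cup C_j=\HH^{n+1}$ if $j\notin\{i-1,i,i+1\}$.
\end{itemize}
Suppose that $x\notin C_i\cup C_j$. The component of $x$ in $\R^{2,1}$ has the form $Ry$, with $y\in\HH^2$ and $R^2\geq|u_i(x)|^2+|u_j(x)|^2$. Let $d_i$ and $d_j$ be the signed distances from $y$ to the lines containing $s_i$ and $s_j$, counted positively on the side of $P$. Then $d_i+d_j\geq\ell$. On the other hand $\sinh d_i=\langle y,e_i\rangle\leq k|u_i(x)|/R$, and similarly for $j$. As $\arsinh$ is increasing and concave on $[0,\infty)$, we obtain $\ell\leq 2\arsinh(k/\sqrt2)$. This means that $\cosh\ell\leq 1+k^2=\frac{12}5<1+\sqrt2$, a contradiction.

The set $C=\bigcap_iC_i$ is open and contains $o$. Write the elements of $H$ as words of minimal length in the alphabet $\bigcup_i(Q_i-\{1\})$. We prove by induction on the length that $hC\subset C_i$ whenever no minimal word for $h$ begins with a letter from $Q_i$.

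This is clear for $h=1$. Otherwise, take a minimal word $h=ah'$ with $a\in Q_j$, $j\neq i$. No minimal word for $h'$ begins in $Q_j$, so $h'C\subset C_j$. If $j\neq i\pm1$, then $hC\subset aC_j\subset C_i$ by (a) and (c). If $j=i\pm1$, then $a$ commutes with $Q_i$, so no minimal word for $h'$ begins in $Q_i$. Hence $h'C\subset C_i$, and (b) completes the induction.

Now let $h\neq1$ and take a minimal word $h=ah'$ with $a\in Q_j$. Then $hC\subset aC_j$ is disjoint from $C$. This proves the proposition.
\end{proof}

\subsection{Marked rectangles}
\begin{definition}
Four points $x_{\pm\pm}$ of $\HH^{n+1}$ form a \emph{rectangle of type} $(t_1,t_2)$ if the hyperbolic cosine of the distance between two of them is $1+2t_1$, $1+2t_2$ or $1+2t_1+2t_2$, according to whether they differ in the first sign only, in the second sign only, or in both. The rectangle is \emph{marked} if each $x_{\pm\pm}$ is fixed by the two groups $Q_i$ for which $v_{\pm\pm}\in s_i$.
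\end{definition}

\begin{lemma}\label{marked}
Let $t_j=\frac{19}4(1-z_j)$ with $|z_j|\leq\frac1{12}$, for $j=1,2$. Then there is a marked rectangle of type $(t_1,t_2)$.
\end{lemma}
\begin{proof}
The two cases being symmetric, assume that $t_1\leq t_2$. Put $\lambda=\sqrt{t_1}/\varsigma$. We have
\[\lambda^2-1-(t_2-t_1)\geq\tfrac{209}{48}(\sqrt2-1)-1-\tfrac{19}{24}>0.01.\]
So there are orthogonal vectors $w_0,w_1\in W$ with $|w_1|^2=t_2-t_1$ and $|w_0|^2=\lambda^2-1-|w_1|^2$. The points
\[x_{\epsilon_1\epsilon_2}=\lambda v_{\epsilon_1\epsilon_2}+w_0+\epsilon_2w_1\]
lie in $\HH^{n+1}$. Changing the first or the second sign moves them by orthogonal vectors of squared lengths $4t_1$ and $4t_2$. Since $\cosh d(x,y)=1+\frac12\langle x-y,x-y\rangle$, they form a rectangle of type $(t_1,t_2)$. Finally, $x_{\epsilon_1\epsilon_2}$ is orthogonal to $E_i$ when $v_{\epsilon_1\epsilon_2}\in s_i$.
\end{proof}

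\section{Proof of Theorem \ref{gap}}
\subsection{Outline}
Fix a compact set $D\subset X$, move the building by an element $g\in G$, and keep the chambers which lie over $D$. They carry no $2$-cycle, so on average there are no more chambers than edges. Since the building is very thick, only an exponentially small proportion of the rectangles with one corner in $D$ can have all their corners in $D$. The Cauchy--Schwarz inequality turns this into an exponentially small bound for a spherical average of fixed radius, and Lemma \ref{spectral} then bounds $\delta(\Gamma)$. In small dimensions we replace the building by $\HH^4$.

\subsection{Few rectangles fit in a compact set}
\begin{proposition}\label{rectangle}
If $x_{\pm\pm}$ is a marked rectangle and $D\subset X$ is compact, then
\[m_D(x_{++},x_{+-},x_{-+},x_{--})\leq\frac8q\,\vol(D).\]
\end{proposition}
\begin{proof}
By Proposition \ref{discrete} the results of section 2 apply to $H$ and $\Sigma$. Let $x(i)$ be the corner of the rectangle corresponding to the vertex $v_{\pm\pm}$ which lies on $s_i$.

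For $g\in G$, let $V_g\subset\ell^2C_2$ be the closed span of the cells $hP$ such that all four points $ghx_{\pm\pm}$ lie in $\widetilde D$. Let $V'_g\subset\ell^2C_1$ be the closed span of the edges $hs_i$ such that $ghx(i)\in\widetilde D$. This last condition depends only on the edge, because its stabilizer fixes $hx(i)$. We obtain two families, with
\[\Dim V=m_D(x_{++},x_{+-},x_{-+},x_{--}),\qquad\Dim V'=\frac8q\vol(D).\]
By construction $\partial V_g\subset V'_g$. The cells spanning $V_g$ are sent by $g\iota$ into a bounded neighborhood of $\widetilde D$, and hence of $\Gamma o$. So $V_g\cap\ker\partial=0$ by Lemma \ref{cycles}, and Lemma \ref{rank} gives $\Dim V\leq\Dim V'$.
\end{proof}

\subsection{End of proof of Theorem \ref{gap}(1)}
We may assume that $n\geq 4$ and $\delta(\Gamma)=n-\varepsilon>\frac n2$, the statement being trivial otherwise. Let $r$ be defined by $\cosh^2r=20$.

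Split $\R^{n+1}=\R^{n_1}\oplus\R^{n_2}$ with $n_1,n_2\geq\frac n2$. For unit vectors $a\in\R^{n_1}$ and $b\in\R^{n_2}$ the point
\[x(a,b)=\Big(\sqrt{20},\ \sqrt{19/2}\;a,\ \sqrt{19/2}\;b\Big)\in\HH^{n+1}\]
is at distance $r$ from $o$. Let $a,a',b,b'$ be independent uniformly distributed unit vectors, and write $\mathbb E$ for the expectation. For a compact set $D\subset X$ put $f_g(a,b)=1_{\widetilde D}(g\,x(a,b))$. Two applications of the Cauchy--Schwarz inequality give
\[\mathbb E\big[f_g(a,b)f_g(a,b')f_g(a',b)f_g(a',b')\big]\geq\big(\mathbb Ef_g(a,b)\big)^4.\]
The average of $\mathbb Ef_{gk}(a,b)$ over the rotations $k$ about $o$ is $A_r1_D(\Gamma go)$. We integrate over $\Gamma\backslash G$ and apply Jensen's inequality to the average over $k$. This yields
\begin{equation}\label{box}
\int_X(A_r1_D)^4\leq\mathbb E\,m_D\big(x(a,b),x(a,b'),x(a',b),x(a',b')\big).
\end{equation}

The four points in (\ref{box}) form a rectangle of type $(t_1,t_2)$, where $t_j=\frac{19}4(1-z_j)$, $z_1=\langle a,a'\rangle$ and $z_2=\langle b,b'\rangle$. If $|z_1|,|z_2|\leq\frac1{12}$, this rectangle is congruent to a marked one by Lemma \ref{marked}, and Proposition \ref{rectangle} applies. Otherwise we use the trivial bound $m_D\leq\vol(D)$.

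By the standard estimate for spherical caps (\cite{Ba}, Lemma 2.2), the probability that $|z_j|>\frac1{12}$ is at most $2e^{-n_j/288}\leq 2e^{-n/576}$. Also $q\geq e^{(n-3)/576}$ by Lemma \ref{code}. Therefore
\[\int_X(A_r1_D)^4\leq\Big(\frac8q+4e^{-n/576}\Big)\vol(D)\leq\frac{25}2\,e^{-n/576}\vol(D).\]
Lemmas \ref{spectral} and \ref{sets}(1) now give
\[400^{-\varepsilon}=(\cosh r)^{-4\varepsilon}\leq\rho(A_r)^4\leq 200\,e^{-n/576},\]
that is,
\[\varepsilon\geq\frac n{576\log400}-\frac{\log200}{\log400}\geq\frac n{3452}-0.885.\]
The right hand side is larger than $\frac n{3500}-1$, and it is larger than $2$ for $n\geq10^4$. \qed

\subsection{End of proof of Theorem \ref{gap}(2)}
In view of the first part, it suffices to find an absolute constant $\varepsilon_0>0$ such that $\delta(\Gamma)\leq\max(\frac n2,n-\varepsilon_0)$ for all $n\geq3$. The argument is an adaptation of \cite{Bo}, carried out on $4$-dimensional slices.

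Let now $H$ be a fixed torsion-free cocompact lattice in $SO(4,1)$. Let $\Sigma$ be $\HH^4\subset\HH^{n+1}$, with a fixed $H$-invariant triangulation having $c_2$ orbits of triangles. Denote by $B_j$ the closure of $\partial(\ell^2C_{j+1})$ and by $p_j$ the orthogonal projection onto it. Its von Neumann dimension is $\beta_j=\sum_\tau(p_j\tau,\tau)$, the sum being over representatives of the $j$-simplices. Then $c_2=\beta_1+\beta_2+b$, where $b$ is the second $\ell^2$-Betti number of $H$, and $b>0$ (see \cite{Lu}, Thm.~1.62).

Given a compact set $D\subset X$, let $Y_g$ be the subcomplex formed by the simplices all of whose vertices lie in $g^{-1}\widetilde D$. Suppose that a family of subspaces of $B_j$ consists of chains supported on $Y_g$. Its projections satisfy $(\Pi_g\tau,\tau)\leq(p_j\tau,\tau)$, and $\Pi_g\tau=0$ unless $\tau\subset Y_g$. So its dimension is at most $\beta_j\vol(D)$.

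Let $V_g$ be the closed span of the triangles of $Y_g$. By Lemma \ref{cycles} we have $V_g\cap\ker\partial\subset B_2$, and clearly $\overline{\partial V_g}\subset B_1$. Lemma \ref{rank} gives
\[\sum_{[x,y,z]}m_D(x,y,z)=\Dim V\leq(c_2-b)\vol(D),\]
where the sum is over representatives of the triangles. Moreover
\[m_D(x,y,z)\geq m_D(x,y)+m_D(x,z)-\vol(D).\]
Let $A$ be the mean of the $2c_2$ operators $A_{d(x,y)}$ and $A_{d(x,z)}$. We have shown that $(A1_D,1_D)\leq(1-\beta)\vol(D)$, with $\beta=b/(2c_2)$. If $\delta(\Gamma)=n-\varepsilon>\frac n2$, then Lemmas \ref{spectral} and \ref{sets}(2) imply that
\[(\cosh r_0)^{-\varepsilon}\leq\sqrt{1-\beta^2},\]
where $r_0$ is the largest distance between adjacent vertices. Both $r_0$ and $\beta$ are independent of $n$ and $\Gamma$. \qed

\section{Proof of Theorem \ref{main}}
\subsection{Outline}
When $\delta(\Gamma)<n-2$, almost every round $2$-sphere lifts to the universal covering of $M$. This forces the developing map to be injective. The group $\Gamma$ is then convex cocompact, so $M$ bounds a compact aspherical manifold with the same fundamental group. We identify this manifold by the $s$-cobordism theorem.

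\subsection{Lifting round $2$-spheres}
The next result holds in every dimension $n\geq3$. It should be compared with the injectivity theorem of Schoen and Yau (\cite{SY}), whose hypotheses involve the conformal Laplacian.

\begin{proposition}\label{injective}
Let $M$ be a closed connected conformally flat $n$-manifold whose holonomy group $\Gamma$ is discrete and satisfies $\delta(\Gamma)<n-2$. Then $\dev$ is a diffeomorphism from $\widetilde M$ onto $\Omega$, and $\Lambda$ has Hausdorff dimension at most $n-2$. In particular, $\pi_1(M)\cong\Gamma$ and $M$ is conformally equivalent to $\Omega/\Gamma$.
\end{proposition}

Call a round $2$-sphere $S\subset S^n$ \emph{regular} if every component of $\dev^{-1}(S)$ is mapped homeomorphically onto $S$.

\begin{lemma}\label{regular}
Under the same assumptions, almost every round $2$-sphere is regular.
\end{lemma}
\begin{proof}
Let $\widehat M$ be the covering of $M$ associated to the kernel of the holonomy. The group $\Gamma$ acts properly and cocompactly on it, and $\dev$ descends to an equivariant map $\widehat{\dev}:\widehat M\to S^n$. It suffices to show that, for almost every $S$, the components of $\widehat{\dev}{}^{-1}(S)$ are compact. Indeed, they then cover $S$, so they are spheres, and they lift to $\widetilde M$.

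Choose finitely many pairs of compact sets $B_i'\subset{\rm int}(B_i)\subset\widehat M$, each mapped homeomorphically onto a round ball, such that the translates of the $B_i'$ cover $\widehat M$. Suppose that a component $Z$ of $\widehat{\dev}{}^{-1}(S)$ is not compact. Then, for some $i$, it meets $\gamma B_i'$ for infinitely many $\gamma\in\Gamma$. Being closed, connected and non-compact, $Z$ also meets $\gamma\,\partial B_i$.

Thus $\gamma^{-1}S$ contains two points whose spherical distance is bounded from below. The geodesic joining them passes within a fixed distance $R$ of $o$. Consequently, the hyperbolic $3$-plane $L$ bounded by $S$ satisfies $d(\gamma o,L)\leq R$ for infinitely many $\gamma$.

Now fix any $3$-plane $L$. Its $R$-neighborhood meets the sphere of radius $t$ about $o$ in a set of area $O(e^{2t})$, whereas the area of this sphere has order $e^{nt}$. For a uniformly distributed rotation $k$ about $o$, the probability that $d(\gamma o,kL)\leq R$ is therefore $O(e^{-(n-2)d(o,\gamma o)})$. This is summable over $\Gamma$. By the Borel--Cantelli lemma, almost every $kL$ is close to only finitely many points $\gamma o$. We conclude by Fubini's theorem.
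\end{proof}

\begin{proof}[Proof of Proposition \ref{injective}]
Four generic points lie on a unique round $2$-sphere. By Lemma \ref{regular} we can choose a point $\infty$ in the open set $\Omega_0=\dev(\widetilde M)$ such that almost every affine $2$-plane of $\R^n=S^n-\{\infty\}$, completed by $\infty$, is regular.

Suppose that $\dev$ is not injective. Then there is a closed polygon in $\R^n$, with vertices $x_0,x_1,\ldots,x_m=x_0$, which has a lift to $\widetilde M$ with vertices $p_0,\ldots,p_m$ and $p_m\neq p_0$. This property persists when the vertices are moved slightly. So we can assume that the planes spanned by $x_0,x_j,x_{j+1}$ are regular, for $1\leq j\leq m-2$.

We claim that the segment $[x_0,x_j]$ has a lift joining $p_0$ to $p_j$, for $1\leq j\leq m-1$. This holds for $j=1$. Assume it for some $j\leq m-2$, and consider the component containing $p_0$ of the preimage of the plane spanned by $x_0,x_j,x_{j+1}$. It contains $p_j$, hence also the lift of $[x_j,x_{j+1}]$ which ends at $p_{j+1}$. As it is mapped homeomorphically, the claim follows for $j+1$. For $j=m-1$ the uniqueness of lifts gives $p_m=p_0$, a contradiction.

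Thus $\dev$ is injective. It follows that the holonomy homomorphism is injective and that $\Gamma$ acts properly and cocompactly on $\Omega_0$. Hence $\Omega_0$ is contained in $\Omega$ and closed in it. Every regular sphere through $\infty$ lies in $\Omega_0$. So $\Omega_0$ is dense in $S^n$, and $\Omega_0=\Omega$.

Finally, almost every affine $2$-plane misses $\Lambda$, so almost every orthogonal projection of $\Lambda$ to an $(n-2)$-plane has measure zero. The projection theorem of Marstrand and Mattila (\cite{Ma}, chapter 9) shows that $\Lambda$ has Hausdorff dimension at most $n-2$.
\end{proof}

\subsection{End of proof of Theorem \ref{main}}
We first check that $\delta(\Gamma)<n-2$. In case (1) this is Theorem \ref{gap}. In case (2) we use two facts. The critical exponent is unchanged when passing to a subgroup of finite index. It is also unchanged when passing from a non-elementary discrete group to a normal subgroup with amenable quotient, by a theorem of Roblin (\cite{Ro}).

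The commutator subgroup of a closed hyperbolic surface group has infinite index after passing to the orientable double cover, so it is free. A closed hyperbolic $3$-manifold has a finite covering which fibers over the circle, by Agol's theorem (\cite{Ag}). The commutator subgroup of the fiber group is then a free normal subgroup with solvable quotient. So Theorem \ref{gap} applies in case (2) as well.

By Proposition \ref{injective}, $M=\Omega/\Gamma$ and $\Omega$ is simply connected. Chang, Qing and Yang (\cite{CQY}) proved that a non-elementary Kleinian group is geometrically finite if $\Omega/\Gamma$ is compact and $\Lambda$ has Hausdorff dimension smaller than $n$. Elementary groups are geometrically finite in any case. There is no cusp of rank smaller than $n$, since $\Omega/\Gamma$ is compact. There is no cusp of rank $n$, since $\Gamma$ does not contain $\Z^n$. Hence $\Gamma$ is convex cocompact, and
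\[\overline X=(\HH^{n+1}\cup\Omega)/\Gamma\]
is a compact aspherical manifold with boundary $M$. The inclusion of $M$ induces an isomorphism of fundamental groups.

Let $K$ be a wedge of circles with fundamental group $\Gamma$ in case (1), and let $K=F$ in case (2). By general position there is an embedding of $K$ in the interior of $\overline X$ which is a homotopy equivalence. Its regular neighborhood $\mathcal N$ is a handlebody with handles of index $0$ and $1$ in the first case, and a disk bundle over $F$ in the second.

Set $\mathcal W=\overline X-{\rm int}(\mathcal N)$. As $K$ has codimension at least $3$, the inclusions of $\partial\mathcal N$ and $M$ into $\mathcal W$ induce isomorphisms of fundamental groups. By excision $H_*(\mathcal W,\partial\mathcal N;\Z\Gamma)=0$, and by duality $H_*(\mathcal W,M;\Z\Gamma)=0$. So $\mathcal W$ is an $h$-cobordism. The Whitehead group of $\Gamma$ vanishes, by \cite{St} for free groups and by \cite{FJ} for fundamental groups of closed hyperbolic manifolds. The $s$-cobordism theorem shows that $\overline X$ is diffeomorphic to $\mathcal N$. Therefore $M$ is diffeomorphic to $\partial\mathcal N$, which has the required form.

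It remains to see that $\Gamma$ is a Schottky group in case (1). Let $r$ be its rank. Cutting $M$ along the belt spheres of the $r$ handles of index $1$ gives a sphere with $2r$ holes. It lifts to a fundamental domain in $\Omega$, whose $2r$ boundary spheres are paired by a basis of $\Gamma$. By the generalized Schoenflies theorem, the complementary regions of this domain in $S^n$ are $2r$ disjoint topological balls. \qed

\begin{proof}[Proof of Corollary \ref{handlebody}]
The limit set has Hausdorff dimension $\delta(\Gamma)<n-2$, so $\Omega$ is non-empty and connected. Then $M=\Omega/\Gamma$ is a closed connected conformally flat manifold with holonomy group $\Gamma$. The proof above shows that $\Gamma$ is a Schottky group and that $\overline X$ is a handlebody.
\end{proof}

\section{More about the critical exponent}
\begin{remark}
The bound in Theorem \ref{gap} has the right order of growth, since there are discrete free groups with $\delta\geq\frac{n-1}2$. To see this, cover almost all of $S^n$ by disjoint closed round balls of small radii $r_i$. Almost every great circle meets infinitely many of them, so $\sum_ir_i^{n-1}=\infty$ (see \cite{We}). The inversions in their boundaries generate a discrete group with a free subgroup of index $2$, and they move $o$ by $2\log(1/r_i)+O(1)$. It would be interesting to know whether the supremum of $\delta$ over discrete free groups is asymptotic to $\frac n2$.
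\end{remark}

\begin{remark}
The assumption $\delta(\Gamma)<n-2$ in Proposition \ref{injective} cannot be relaxed. The product of a closed hyperbolic $(n-1)$-manifold with a circle of length $2\pi$ is conformally flat, has discrete holonomy with $\delta=n-2$, and its developing map is not injective.
\end{remark}

\begin{remark}
By Roblin's theorem, the bounds of Theorem \ref{gap} hold for every non-elementary discrete group which virtually has a free normal subgroup with amenable quotient. This includes free products of abelian groups and free-by-cyclic groups. For $n\geq10^4$, a closed conformally flat $n$-manifold with such a holonomy group therefore has an injective developing map.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18 (2013), 1045--1087.
\bibitem{Ba} K. Ball, \emph{An elementary introduction to modern convex geometry}, in Flavors of geometry, MSRI Publ. 31, Cambridge Univ. Press, 1997, 1--58.
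\bibitem{BC} M. Bestvina and D. Cooper, \emph{A wild Cantor set as the limit set of a conformal group action on $S^3$}, Proc. Amer. Math. Soc. 99 (1987), 623--626.
\bibitem{Bou} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997), 245--268.
\bibitem{Bo} L. Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. 164 (2015), 569--615.
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CQY} S.-Y. A. Chang, J. Qing and P. Yang, \emph{On finiteness of Kleinian groups in general dimension}, J. Reine Angew. Math. 571 (2004), 1--17.
\bibitem{DDM} M. do Carmo, M. Dajczer and F. Mercuri, \emph{Compact conformally flat hypersurfaces}, Trans. Amer. Math. Soc. 288 (1985), 189--203.
\bibitem{Do} P. Doyle, \emph{On the bass note of a Schottky group}, Acta Math. 160 (1988), 249--284.
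\bibitem{FJ} F. T. Farrell and L. E. Jones, \emph{$K$-theory and dynamics. I}, Ann. of Math. 124 (1986), 531--569.
\bibitem{Fu} L. Funar, \emph{On the topology of closed manifolds with quasi-constant sectional curvature}, arXiv:1406.0327.
\bibitem{Ga} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.
\bibitem{Go} W. Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for $3$-manifolds}, Trans. Amer. Math. Soc. 278 (1983), 573--583.
\bibitem{Hou} Y. Hou, \emph{Higher dimensional Kleinian groups of small Hausdorff dimension are classical Schottky groups II}, arXiv:2611.03335.
\bibitem{Kam} Y. Kamishima, \emph{Conformally flat manifolds whose development maps are not surjective. I}, Trans. Amer. Math. Soc. 294 (1986), 607--623.
\bibitem{Ka1} M. Kapovich, \emph{Conformally flat metrics on $4$-manifolds}, J. Differential Geom. 66 (2004), 289--301.
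\bibitem{Ka2} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005), 1915--1951.
\bibitem{Ka3} M. Kapovich, \emph{Kleinian groups in higher dimensions}, Progr. Math. 265, Birkh\"auser, 2007, 485--562.
\bibitem{Ku} N. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. 50 (1949), 916--924.
\bibitem{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem{Mas} B. Maskit, \emph{A characterization of Schottky groups}, J. Analyse Math. 19 (1967), 227--230.
\bibitem{Mat} S. Matsumoto, \emph{Foundations of flat conformal structure}, Adv. Stud. Pure Math. 20, Kinokuniya, 1992, 167--261.
\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.
\bibitem{PS} R. Phillips and P. Sarnak, \emph{The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups}, Acta Math. 155 (1985), 173--241.
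\bibitem{Pi} U. Pinkall, \emph{Compact conformally flat hypersurfaces}, in Conformal geometry, Aspects Math. E12, Vieweg, 1988, 217--236.
\bibitem{Ro} T. Roblin, \emph{Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative}, Israel J. Math. 147 (2005), 333--357.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.
\bibitem{St} J. Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. 82 (1965), 354--363.
\bibitem{Su} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987), 327--351.
\bibitem{We} O. Wesler, \emph{An infinite packing theorem for spheres}, Proc. Amer. Math. Soc. 11 (1960), 324--326.
\end{thebibliography}

\end{document}
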